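# Finite isoperimetric mass forces asymptotic flatness for $C^0$ metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a continuous Riemannian metric in dimension $n\ge3$ that, near infinity, has nonnegative scalar curvature in the sense of Ricci flow and is $(1+\varepsilon(n))$-bilipschitz to the Euclidean metric $\delta$. No decay is assumed. We show that if Huisken's isoperimetric mass of $g$ is finite, then there is a coordinate chart at infinity in which $g-\delta\in L^{2n/(n-2)}$. The exponent is optimal. The $C^0$ ADM mass exists in such charts and is independent of the chart, and its positive part is the isoperimetric mass.

## 1. Introduction

Lower scalar curvature bounds are preserved under uniform convergence of metrics [Gro, Bam1], and they can be defined for continuous metrics by means of Ricci flow [BG1]. This suggests that mass, too, should need only $C^0$ information. Recall that the ADM mass is given in a chart at infinity by
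$$m_{ADM}(g)=\lim_{r\to\infty}\frac1{2(n-1)\omega}\int_{|x|=r}(\partial_ig_{ij}-\partial_jg_{ii})\nu^j\,dS,\qquad \omega=|\mathbb S^{n-1}|.$$
Bartnik [Bar] and Chruściel [Chr] showed that it is an invariant if the scalar curvature is integrable and
$$|g-\delta|=O(|x|^{-\tau})\quad\text{for some }\tau>\tfrac{n-2}2,\tag{1.1}$$
with corresponding decay of derivatives. At slower rates the limit depends on the chart, even for flat metrics [DS].

Burkhardt-Guim [BG2] removed the derivatives: an averaged form of the ADM integral has a chart-independent limit for continuous metrics that satisfy (1.1) and have nonnegative scalar curvature in the sense of Ricci flow. Positive mass theorems for masses of this kind appear in [MY, BG3]. For metrics with a weak derivative, (1.1) can be replaced by integral decay [LM, LeF].

A second definition, due to Huisken [Hui], uses no coordinates. For a bounded set $\Omega$ of finite perimeter, define $\rho(\Omega)$ by $|\partial\Omega|=\omega\rho(\Omega)^{n-1}$, and let
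$$m(\Omega)=\frac{2}{\omega\rho(\Omega)^2}\Big(|\Omega|-\frac\omega n\rho(\Omega)^n\Big),\qquad m_{\rm iso}(g)=\sup_{(\Omega_j)}\limsup_{j\to\infty}m(\Omega_j),$$
where the supremum is over exhaustions.

For smooth asymptotically flat $3$-manifolds with nonnegative scalar curvature, $m_{\rm iso}=m_{ADM}$ [FST, JL, CESY, BFM]. Benatti–Fogagnolo [BF] obtained a version of this for smooth $3$-manifolds whose only asymptotic hypothesis is (1.1). Yu [Yu] proved the equality for $C^2$-asymptotically flat metrics of positive mass when $n\ge4$. See also [JLU, GH, FGP].

All of these identifications assume that the metric decays. We prove that the decay is a consequence of finite mass.

**Theorem 1.1.** *For each $n\ge3$ there are $\varepsilon_0(n),c(n)>0$ for which the following is true. Let $g$ be a continuous metric on $M^n$ with nonnegative scalar curvature in the sense of Ricci flow outside a compact set. Suppose that $M$ has a chart at infinity $\Phi$ with*
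$$\varepsilon(\Phi):=\limsup_{|x|\to\infty}|\Phi_*g-\delta|<\varepsilon_0 .$$
*Then $m_{\rm iso}(g)<\infty$ if and only if there is a chart at infinity $\Phi'$ such that $\varepsilon(\Phi')\le c(n)\varepsilon(\Phi)$,*
$$\Phi'_*g-\delta\in L^{\frac{2n}{n-2}},\tag{1.2}$$
*and the $C^0$ ADM mass $m(g,\Phi')$ is finite. In this case $m(g,\Phi')$ is independent of $\Phi'$, and*
$$m_{\rm iso}(g)=\max\{m(g,\Phi'),0\}.$$

Condition (1.2) is the integral form of (1.1), since $|x|^{-\tau}$ lies in $L^{2n/(n-2)}$ near infinity exactly when $\tau>\frac{n-2}2$. The exponent cannot be lowered, even for smooth metrics (Remark 2.6). If $g\to\delta$ in the given chart, however slowly, then the same is true in the new chart.

One may compare Theorem 1.1 with the constructions of coordinates at infinity by Bando–Kasue–Nakajima [BKN] and Nerz [Ner]. Those results assume decay of curvature, while we assume only a sign for the scalar curvature.

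Our results also answer the isoperimetric part of [BG2, Question 1].

**Corollary 1.2.** *Let $n\geq3$, and let $g$ be a continuous metric that satisfies (1.1) and has nonnegative scalar curvature in the sense of Ricci flow near infinity. Then $m_{\rm iso}(g)$ is the positive part of the $C^0$ mass of [BG2], normalized as above.*

This is a special case of Theorem 2.5 below.

Some asymptotic hypothesis is needed in Theorem 1.1. For $n\ge4$, the product of $\mathbb H^{n-2}$ with a small round $2$-sphere has positive scalar curvature and satisfies a linear isoperimetric inequality. We do not know the answer to the following.

**Question.** Does finite mass still force integral decay if the end is only assumed to be bilipschitz to a Euclidean end, with an arbitrary constant?

## 2. Technical Introduction

We write $B_r=B(0,r)$, $2^*=\frac{2n}{n-2}$ and $\gamma=\frac{n-2}4$.

**Definition 2.1.** A *chart at infinity* is a diffeomorphism from the complement of a compact subset of $M$ onto the complement of a closed ball in $\mathbb R^n$. Conditions such as (1.2) are imposed outside some large ball.

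**Definition 2.2.** Fix smooth functions $\zeta_r:\mathbb R^n\to[0,1]$, equal to $1$ on $B_{r/2}$ and supported in $B_{2r}$, with $|\partial^k\zeta_r|\le Cr^{-k}$ for $k\le4$. Let
$$\langle h,\zeta\rangle=\int(h_{ij}\partial_i\partial_j\zeta-h_{ii}\Delta\zeta)\,dx,\qquad m(g,\Phi)=\limsup_{r\to\infty}\frac{\langle\Phi_*g-\delta,\zeta_r\rangle}{2(n-1)\omega}.$$
We call $m(g,\Phi)$ the *$C^0$ ADM mass*.

Thus $\langle h,\zeta\rangle$ is the linearized scalar curvature of $h$ tested against $\zeta$. For radial $\zeta_r$ it is the local mass of [BG2, Definition 2.1], up to normalization. The $r$-dependent weights used there are also covered: they converge smoothly and are exponentially small away from a compact subinterval of $(.9,1.1)$, so they can be truncated.

**Definition 2.3** ([BG1], [BG2, Definition 2.3]). A continuous metric has *nonnegative scalar curvature in the sense of Ricci flow* on an open set if there is $\beta\in(0,\frac12)$ such that, near each point $x$ of the set, it agrees in some chart with the initial data of a Ricci-DeTurck flow $g_t$ on $\mathbb R^n$ as in [KL] satisfying
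$$\inf_{C>0}\liminf_{t\searrow0}\inf_{B(x,Ct^\beta)}R(g_t)\ge0 .$$

For $C^2$ metrics this is the usual condition. Theorem 1.1 follows from the next two results, with $\varepsilon_0=\bar\varepsilon/c(n)$. In both, $g$ satisfies Definition 2.3 outside a compact set, and $\Phi$ is a chart at infinity with $\varepsilon(\Phi)<\bar\varepsilon$, where $\bar\varepsilon=\bar\varepsilon(n)$ is small.

**Theorem 2.4.** *If $m_{\rm iso}(g)<\infty$, then there is a chart at infinity $\Phi'$ with $\varepsilon(\Phi')\le c(n)\varepsilon(\Phi)$ and $\Phi'_*g-\delta\in L^{2^*}$.*

**Theorem 2.5.** *If $\Phi_*g-\delta\in L^{2^*}$, then $m(g,\Phi)\in(-\infty,\infty]$ and $m_{\rm iso}(g)=\max\{m(g,\Phi),0\}$. The value $m(g,\Phi)$ is independent of the choice of such a chart and of $(\zeta_r)$. When it is finite, the upper limit defining it is a limit.*

We will often use the rigidity estimate of Friesecke–James–Müller [FJM]. For a ball $B$ and $F\in W^{1,2}(B,\mathbb R^n)$ there is $Q\in SO(n)$ with
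$$\int_B|dF-Q|^2\le c(n)\int_B\operatorname{dist}^2(dF,SO(n)).\tag{2.1}$$

**Remark 2.6.** The exponent $2^*$ is optimal. Given $2\le p<2^*$, choose a non-integer $\tau\in(\frac{n-2}2,\frac np)$ and put $f=|x|^{1-\tau}$. Let $k$ be the symmetric tensor with $k_{12}=\partial_3f$, $k_{13}=-\partial_2f$, and all other independent entries zero. Its linearized scalar curvature vanishes, but its linearized Ricci curvature has the nonzero entry $-\frac12(\Delta-\partial_1^2)\partial_3f$.

For $\max\{n-2,\tau\}<s<2\tau$, the metric $(1-|x|^{-s})^{4/(n-2)}(\delta+k)$ has positive, integrable scalar curvature near infinity, so its mass is finite. Suppose that it differed from $\delta$ by an $L^p$ tensor in another chart as above. On a ball away from the origin, the rescaled transition maps would then satisfy $\phi_r^*\delta=\delta+r^{-\tau}k+o(r^{-\tau})$ in $L^2$. By (2.1), after composing with isometries, $r^\tau(\phi_r-\mathrm{id})$ would subconverge weakly to a field $v$ with $\partial_iv_j+\partial_jv_i=k_{ij}$. This is impossible, since $k$ has nonzero linearized curvature.

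The main difficulty is that, without decay, the quadratic terms in the scalar curvature can be far larger than the mass in the given chart. We therefore estimate curvature invariantly and only afterwards choose coordinates.

Section 3 contains the basic estimates for the flow. In Section 4 we use Perelman's entropy to turn finite mass into curvature decay. In Section 5 we use the flat metric at time $t=\infty$ to define coordinates, and prove that the flow has finite total scalar curvature. We prove Theorem 2.4 in Section 6 and Theorem 2.5 in Section 7. Two Euclidean lemmas are deferred to the appendices.

## 3. Preliminaries

### 3.1. Ricci and Ricci-DeTurck flow

Write $\varepsilon=\bar\varepsilon$. After rescaling and interpolating with $\delta$, we may replace $g$ by a continuous metric $g_0$ on $\mathbb R^n$ with $|g_0-\delta|\le\varepsilon$ that agrees with $\Phi_*g$, and satisfies Definition 2.3, outside $B_{1/2}$. Changing the metric on a compact set affects neither mass.

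Constants $c_n$ depend only on $n$, while constants $C$ may depend on $g_0$. We write $\varpi(t)$ for a function of the form $C\max\{1,t^{-c_n\varepsilon}\}$. Its constants will be increased finitely many times, and we take $\varepsilon$ so small that $c_n\varepsilon<\frac18$ throughout.

By [KL, Theorem 4.3] (see [BG2, Lemma 3.2]), there is a smooth solution $(g_t)_{t>0}$ of
$$\partial_tg=-2\operatorname{Ric}-\mathcal L_Xg,\qquad X^k=-g^{ij}\Gamma_{ij}^k,$$
that converges locally uniformly to $g_0$ as $t\searrow0$. The tensor $h=g_t-\delta$ satisfies
$$|\partial^kh|\le c(n,k)\,\varepsilon\, t^{-k/2},\qquad \partial_th=\Delta h+\partial h*\partial h+\partial(h*\partial h).\tag{3.1}$$

We call the integral curves of $X$ *worldlines*. A worldline moves at most $c_n\varepsilon\sqrt t$ during $(0,t]$, and pulling back along worldlines gives a Ricci flow. In our coordinates the heat operator of that flow is $\Box=\partial_t-g^{ij}\partial_i\partial_j$, and $\Box R=2|\operatorname{Ric}|^2$. Curvature norms are always taken with respect to the evolving metric.

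Let $d(x)=\operatorname{dist}(x,B_1)$. Rescaling [BG2, Lemma 5.1 and Remark 2.4] by $d(x)$, and using (3.1) when $d(x)\le C\sqrt t$, gives
$$R_-(x,t)\le C_N\,t^{-1}\big(1+d(x)/\sqrt t\big)^{-N}\quad\text{for all }N.\tag{3.2}$$
This is our only use of Definition 2.3.

The Ricci tensor solves a linear parabolic system whose coefficients are controlled at scale $\sqrt t$ by (3.1). Interior estimates therefore give
$$t^{2+k}|\nabla^k\operatorname{Ric}|^2(x,t)\le C_k\,t^{1-n/2}\int_{t/2}^t\int_{B(x,\sqrt t/2)}|\operatorname{Ric}|^2.\tag{3.3}$$

Let $U_t=\mathbb R^n$ for $t\ge1$ and $U_t=\mathbb R^n\setminus B_3$ for $t<1$. The proof is organized around three conditions:
$$|\Omega|\le\tfrac\omega n\rho(\Omega)^n+C\rho(\Omega)^2\quad\text{for all bounded }\Omega\subset(\mathbb R^n,g_0);\tag{I}$$
$$|\nabla^k\operatorname{Ric}|\le C_k\,t^{-1-k/2-\gamma}\quad\text{for all }k\ge0,\ t\ge1;\tag{D}$$
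$$\int_{U_t}|R|\,dv_t+\int_t^\infty\!\!\int_{U_s}|\operatorname{Ric}|^2dv_s\,ds\le\varpi(t)\quad\text{for all }t>0.\tag{F}$$
By (3.3), (F) implies (D).

### 3.2. Heat kernel estimates and evolution of scalar curvature

Let $K(x,t;z,s)$ be the heat kernel of $\Box$ with respect to $dv_s(z)$, and let $P_{s,t}$ be the corresponding solution operator.

**Lemma 3.1.** *The following estimates hold.*

(a) $\int_{|z-x|>a}K(x,t;z,s)\,dv_s(z)\le Ce^{-a^2/(C(t-s))}$.

(b) $K(x,t;z,1)\le Ct^{-n/2}e^{-|x-z|/\sqrt t}$ *for $t\ge2$.*

(c) $K(x,t;z,s)\le Ct^{-n/2}$ *for $t\ge2$, $s\le1$ and $|z|\ge2$.*

(d) $R_-(x,t)\le C_Nt^{-n/2}(1+|x|/\sqrt t)^{-N}$ *if $t\ge1$ or $|x|\ge2$.*

*Proof.* Part (a) follows by comparison with the supersolutions $e^{\lambda\cdot x+2|\lambda|^2t}$.

For (b), let $w=K(\cdot,\cdot\,;z,1)$, so that $\frac d{dt}\int w\,dv=-\int Rw\,dv$. By (3.1), $\int w\,dv\le t^{c_n\varepsilon}$. Since $K(\cdot,t;\cdot,t/2)$ has a Gaussian upper bound [BG2, Lemma 3.4], we get $w\le Ct^{c_n\varepsilon-n/2}$ for $t\ge2$.

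Now $R_-(t)\le P_{1,t}R_-(1)$, and $R_-(1)$ decays rapidly by (3.2). Hence $\sup R_-(t)$ is integrable on $[1,\infty)$. Differentiating the weighted integral of $w$ now gives
$$\int w\,e^{\lambda\cdot(x-z)}dv_t\le C\exp\big(C|\lambda|^2t+C|\lambda|\sqrt t\big).$$
We use this at time $t/2$ with $|\lambda|=t^{-1/2}$ and apply the Gaussian bound again to obtain (b). Part (d) follows from (b) for $t\ge2$, and from (3.2) for $t\le2$.

For (c), write the conjugate heat operator as $\Box^*=-\partial_s-g^{ij}\partial_i\partial_j+O(s^{-1/2})\cdot\partial+R$. Let $Y=a\sqrt s+d$. Since $d$ is convex, if $a$ is large depending on $\alpha$, then
$$(\Box^*-R)Y^{-\alpha}\ge\tfrac{\alpha a}4s^{-1/2}Y^{-\alpha-1}$$
in the barrier sense. For $s\le1$, (3.2) gives both $R_-\le C_1a\,s^{-1/2}Y^{-1}$ and $R_-\le Cs^{-1/2}Y^{-\alpha-1}$. Take $\alpha=8C_1$. Then $1+C'Y^{-\alpha}$ is a supersolution on $(0,1]$ for large $C'$. It is bounded on $\{|z|\ge2\}$, so (c) follows from (b) and the maximum principle. ∎

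For a time-independent function $\zeta$,
$$\frac d{dt}\int R\zeta\,dv=\int(2|\operatorname{Ric}|^2-R^2)\zeta\,dv+O\Big(\int|R|\big(|\partial^2\zeta|+t^{-1/2}|\partial\zeta|\big)\Big).\tag{3.4}$$
Define
$$\psi_{p,r}=(1+|x-p|^2/r^2)^{-n},\qquad \mu(p,r,T)=1+\int R_+\psi_{p,r}\,dv_T .$$

**Lemma 3.2.** *Assume (D). If $1\le T\le r^2$ and $0<t\le T$, then*
$$\int_{U_t}|R|\psi_{p,r}\,dv_t+\int_t^T\!\!\int_{U_s}|\operatorname{Ric}|^2\psi_{p,r}\,dv_s\,ds\le\varpi(t)\,\mu(p,r,T).$$

*Proof.* On $[1,T]$ take $\zeta=\psi_{p,r}$ and $J=\int R\zeta\,dv+C$. By Lemma 3.1(d), we can choose $C$ so that $J\ge1+\int|R|\zeta\,dv$. Then (3.4) and (D) give
$$J'\ge2\int|\operatorname{Ric}|^2\zeta\,dv-C\big(t^{-1-\gamma}+r^{-2}+r^{-1}t^{-1/2}\big)J .$$
The coefficient of $J$ has bounded integral on $[1,r^2]$, so Gronwall's inequality proves the claim for $t\ge1$.

On $(0,1]$ take $\zeta=\eta^{10}\psi_{p,r}$, where $\eta$ is a cutoff equal to $0$ on $B_2$ and to $1$ outside $B_3$. Using $\eta^8\le t^{-1/4}\eta^{10}+t$ on $B_3$ and $|R|\le c_n\varepsilon/t$, we get the same inequality with coefficient $c_n\varepsilon t^{-1}+Ct^{-3/4}$. We apply Gronwall's inequality again. ∎

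### 3.3. The isoperimetric mass

**Lemma 3.3.** *We have $m_{\rm iso}(g_0)=\limsup_{\rho(\Omega)\to\infty}m(\Omega)$, taken over all bounded sets. In particular, $m_{\rm iso}<\infty$ implies (I).*

*Proof* (cf. [JL]). We always have $|\Omega|\le c_n\rho(\Omega)^n$, so $\rho\to\infty$ along exhaustions. The quantity $m(\Omega)$ increases with the volume and decreases with the area. Adding a bounded amount of area lowers it by $O(1/\rho)$. Hence any sequence with $\rho\to\infty$ can be turned into an exhaustion, at a cost $o(1)$, by adjoining slowly growing balls and passing to a subsequence. For bounded $\rho$, (I) follows from $|\Omega|\le c_n\rho^n$. ∎

## 4. Curvature decay along Ricci-DeTurck flow

In this section $\tau$ denotes a time scale. Let
$$\mathcal W(g,w,\tau)=\int\Big(4\tau|\nabla w|^2-w^2\log\big((4\pi\tau)^{n/2}w^2\big)-nw^2\Big)dv_g .$$
The Euclidean logarithmic Sobolev inequality gives $\mathcal W(\delta,w,\tau)\ge0$ whenever $\int w^2\le1$.

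**Lemma 4.1.** *Assume (I). If $w\ge0$ is smooth and compactly supported, $\int w^2dv_0\le1$, and $w^2\le C'\tau^{-n/2}$, then $\mathcal W(g_0,w,\tau)\ge-C\tau^{1-n/2}$, where $C$ depends also on $C'$.*

*Proof.* If $|\Omega|=\omega r^n/n$, then (I) gives $(\rho(\Omega)/r)^{2n-2}\ge1-C_0r^{2-n}$. By the Pólya–Szegő argument, the decreasing Euclidean rearrangement $w^*(r)$ satisfies
$$\int|\nabla w|^2dv_0\ge\omega\int(1-C_0r^{2-n})_+|(w^*)'|^2r^{n-1}dr .$$
Put $a=\frac32C_0r^{2-n}$. Where $a\le1$, define $\tilde r^n=(1-a)r^n$ and $\tilde w(\tilde r)=w^*(r)$. Then $\tilde r^{n-1}d\tilde r=(1-\frac{2a}n)r^{n-1}dr$. This change of variables multiplies the Dirichlet integrand by
$$\frac{(1-a)^{2-2/n}}{1-2a/n}\le(1-a)^{2-4/n}\le1-\tfrac23a .$$
So $\tilde w$ has no more Dirichlet energy than $w$, and $\int\tilde w^2\le1$.

The zeroth order part of the integrand of $\mathcal W$ is at least $-Cw^2$, and we have discarded at most the fraction $a$ of the volume element. Therefore
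$$\mathcal W(g_0,w,\tau)\ge\mathcal W(\delta,\tilde w,\tau)-C\int_0^\infty(w^*)^2r\,dr .$$
Splitting the last integral at $r=\sqrt\tau$ bounds it by $C\tau^{1-n/2}$. ∎

**Proposition 4.2.** *(I) implies (D).*

The first step of the proof uses the localization from Perelman's pseudolocality theorem [Per, §10]. The second is an $\varepsilon$-regularity statement with a sharp power (cf. [HN]). Differences of heat kernel potentials are used in a similar way in [Bam2].

*Proof. Step 1.* Fix $x$ and a large $T$. Let $\tau=T-s$ and $u=K(x,T;\cdot,s)=(4\pi\tau)^{-n/2}e^{-f}$, and put
$$S=\operatorname{Ric}+\nabla^2f-\frac g{2\tau},\qquad v=\big(\tau(2\Delta_g f-|\nabla f|^2+R)+f-n\big)u .$$
Then $\Box^*v=-2\tau|S|^2u$ and $v\le0$. See [Per, §9], and [CTY] for complete flows with bounded curvature and curvature derivatives.

Let $\chi$ be a cutoff supported in $\{2<|z|<2D\}$ and equal to $1$ on $\{3\le|z|\le D\}$, with bounded gradient. Let $0<\sigma<1$. We test the equation for $v$ against the Dirichlet heat flows of $\chi^2$ on an exhaustion. The boundary terms have a favorable sign because $v\le0$, so
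$$\int_\sigma^T\!\!\int2\tau|S|^2u\,P_{\sigma,s}(\chi^2)\,dv_s\,ds\le-\int v\chi^2dv_\sigma .\tag{4.1}$$
At time $\sigma$, with $w=\chi\sqrt u$, integration by parts gives
$$\int v\chi^2=\mathcal W(g_\sigma,w,\tau)+\tau\int Rw^2-\int\big(4\tau|\nabla\chi|^2-\chi^2\log\chi^2\big)u .$$

Take $D$ large, depending on $x$ and $T$ but not on $\sigma$. By Lemma 3.1(a) and (c), the last integral is at most $CT^{1-n/2}$, and $w^2\le CT^{-n/2}$. As $\sigma\to0$, the term involving $R$ is at least $-o(1)$ by (3.2). Since $g_\sigma\to g_0$ uniformly on the support of $\chi$, Lemma 4.1 applied to $(1-o(1))w$ gives $\mathcal W(g_\sigma,w,\tau)\ge-CT^{1-n/2}-o(1)$.

Lemma 3.1(a) and (b) give $P_{\sigma,s}1_{B_3}\le Cs^{-n/2}$ for $s\ge2$. Hence $P_{\sigma,s}(\chi^2)\ge\frac12$ on $B(x,3\sqrt T)\times[\frac T3,\frac{2T}3]$ when $T$ and $D$ are large. Now (4.1) yields
$$\int_{T/3}^{2T/3}\!\!\int_{B(x,3\sqrt T)}\tau|S|^2u\le CT^{-2\gamma},\tag{4.2}$$
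with $C$ independent of $x$.

*Step 2.* Rescale time $T$ to $1$ and write $\kappa=T^{-\gamma}$. The left side of (4.2) is scale invariant. Let $f_a,S_a$ correspond to the base points $x_0=x$ and $x_a=x+\mathbf e_a$, $1\le a\le n$.

Fundamental solutions depend continuously on the coefficients. So by (3.1), for small $\varepsilon$, each $f_a$ is $C^2$-close to $|z-x_a|^2/4\tau$ on $\mathcal Q=B(x,2)\times[\frac13,\frac23]$. Thus the forms $\xi_a=d(f_a-f_0)$ are a uniformly nondegenerate coframe on $\mathcal Q$. By (4.2),
$$\|\nabla\xi_a\|_{L^2(\mathcal Q)}=\|S_a-S_0\|_{L^2(\mathcal Q)}\le C\kappa .$$

The Ricci identity expresses $\operatorname{Rm}$ through the tensors $\nabla(\nabla\xi_a)$ and the dual frame. For a space-time cutoff $\chi$ in $\mathcal Q$, one integration by parts therefore gives
$$\|\chi^2\operatorname{Rm}\|_2^2\le C\kappa\big(\|\chi^3\nabla\operatorname{Rm}\|_2+\|\chi^2\operatorname{Rm}\|_2\big).$$
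We regard the evolution equation of $\operatorname{Rm}$ as a linear system with bounded coefficients. Its energy inequality gives $\|\chi^3\nabla\operatorname{Rm}\|_2\le C\|\chi^2\operatorname{Rm}\|_2$. Hence $\|\chi^2\operatorname{Rm}\|_2\le C\kappa$, and interior estimates give $|\nabla^k\operatorname{Rm}|(x,\frac12)\le C_k\kappa$.

Scaling back proves (D) for large times. For the remaining times it follows from (3.1). ∎

## 5. Distortion of volume and area along Ricci flow

Throughout this section we assume (D).

### 5.1. Coordinates from infinite time

By (D), the Ricci flow associated to $g_t$ converges smoothly as $t\to\infty$ to a metric that is uniformly equivalent to its time-one slice. The limit is complete, simply connected and flat, so it is Euclidean.

We obtain orientation-preserving diffeomorphisms $F_t$ of $\mathbb R^n$, constant along worldlines, such that $\tilde g_t=(F_t)_*g_t$ is a Ricci flow converging to $\delta$. We write $y=F_t(x)$ and normalize $F_1(0)=0$. The maps $F_t$ are uniformly bilipschitz for $t\ge1$, and
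$$|F_t-F_1|\le C(1+\sqrt t)\quad\text{for all }t>0.\tag{5.1}$$
Fix $L\ge1$ such that the worldlines with $|y|\ge L$ lie in $\{|x|\ge4\}$ for $t\le1$. We now work in the $y$-coordinates.

Let
$$b(T)=\sup_{t\ge T}\ t^\gamma\big\|\,t|\operatorname{Ric}|+t^{3/2}|\nabla\operatorname{Ric}|\,\big\|_\infty ,$$
which is bounded for $T\ge1$. Integrating from $t=\infty$ gives $|\tilde g_t-\delta|+\sqrt t\,|\Gamma|\le Cb(t)t^{-\gamma}$ for $t\ge1$. Hence, with $\Delta$ the Euclidean Laplacian,
$$|\partial_tR-\Delta R|\le C\,b(t)\,t^{-1-n/2}\quad\text{for }t\ge1 .\tag{5.2}$$

Let $e_a$ be Uhlenbeck's orthonormal frame, defined by $\partial_te_a=\operatorname{Ric}(e_a)$ and $e_a(\infty)=\partial_a$. Put
$$H=\int_t^\infty R\,ds,\qquad A^i_a=e^{H/2}e_a^i,\qquad \Lambda=\int_t^\infty|\operatorname{Ric}|\,ds .$$
The volume element of $\tilde g_t$ is $e^Hdy$. The area element of a hypersurface with Euclidean unit normal $\nu$ is $\mathsf a(\nu)\,dS$, where
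$$\mathsf a(\nu)=e^{H/2}|A^T\nu| .$$

The factor $e^{H/2}$ in $A$ is chosen so that
$$\partial_tA=\big(\operatorname{Ric}-\tfrac12R\,\mathrm{Id}\big)A.\tag{5.3}$$
Since the Einstein tensor is divergence free, the Euclidean divergence $(\operatorname{div}A)_a=\partial_iA^i_a$ changes only by quadratic terms:
$$|\partial_t\operatorname{div}A|\le\varpi\,|\operatorname{Ric}|\,(|\Gamma|+|\partial A|).$$
Here we used $e^{c_n\Lambda}\le\varpi$, which follows from (3.1) and (D). Integrating the evolution equations of $\Gamma$ and $\nabla e_a$ gives $|\Gamma|+|\partial A|\le\varpi\int_t^\infty|\nabla\operatorname{Ric}|\,ds$. Thus $|\operatorname{div}A|\le Z$, where
$$Z(y)=\int_0^\infty\varpi(t)\,|\operatorname{Ric}|(y,t)\int_t^\infty|\nabla\operatorname{Ric}|(y,s)\,ds\,dt .$$
For a large $c_n\ge n$, we also set
$$E(y)=e^{c_n\Lambda(y,0)}-1\le\int_0^\infty\varpi\,|\operatorname{Ric}|\,dt .$$

We next remove the region where the scalar curvature is uncontrolled. Let $\eta$ be a cutoff equal to $0$ on $B_L$ and to $1$ outside $B_{2L}$. For a time $\sigma\in(0,1]$, we henceforth write $A$ and $H$ for $I+\eta(A(\sigma)-I)$ and $\eta H(\sigma)$. We set $E=Z=0$ on $B_L$, and add $|\partial\eta|E$ to $Z$. Then, uniformly in $\sigma$,
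$$\begin{gathered}|A-I|+|H|+|e^H-1|+|\mathsf a(\nu)-1|\le CE,\qquad|\operatorname{div}A|\le CZ,\\ e^H=1+H+O(E^2),\qquad\operatorname{tr}A=n+\tfrac{n-2}2H+O(E^2),\\ \mathsf a(\nu)=1+\tfrac12H+(A-I)\nu\cdot\nu+O(E^2).\end{gathered}\tag{5.4}$$
The formula for $\operatorname{tr}A$ comes from integrating the trace of (5.3). None of these estimates requires $E$ to be small.

Let $\mu^*(r)=\sup_p\mu(p,r,r^2)$. This is finite by (3.1).

**Lemma 5.1.** *Let $0<\theta\le\frac12$ and $T=\theta r^2\ge1$. For every ball $B$ of radius $2r$,*
$$\int_0^T\!\!\int_{B\setminus B_L}|R|\,dy\,dt\le C\theta r^2\mu^*(r),\qquad\int_B(E^2+rZ)\,dy\le r^2\big(C\theta^{1/2}\mu^*(r)+C_\theta\,b(T)^2\big),$$
*where $C$ does not depend on $\theta$.*

*Proof.* For $t\le r^2$, the sets $F_t^{-1}(B)$ lie in a single ball of radius $Cr$, and $dy\le\varpi\,dv_t$. So the first estimate follows from Lemma 3.2.

Write $\mu^*=\mu^*(r)$, and let $\|\cdot\|$ be the norm of $L^2(B\setminus B_L,dy)$. By (3.3), Lemma 3.2 and the definition of $b$,
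$$\|\operatorname{Ric}(t)\|+\sqrt t\,\|\nabla\operatorname{Ric}(t)\|\le\begin{cases}\varpi\,(\mu^*/t)^{1/2},&t\le T,\\ C\,b(T)\,r^{n/2}t^{-1-\gamma},&t\ge T.\end{cases}\tag{5.5}$$
For $1\le t\le2$ we have also used that the curvature is bounded on $B_3\times[\frac12,1]$. Minkowski's inequality now gives
$$\|E\|\le C(T\mu^*)^{1/2}+C_\theta b(T)r,\qquad\Big\|\int_t^\infty|\nabla\operatorname{Ric}|\,ds\Big\|\le\varpi\,(\mu^*)^{1/2}\log_+\frac Tt+C_\theta b(T).$$
Multiplying the last bound by $\varpi\|\operatorname{Ric}(t)\|$ and integrating in $t$ gives $\int_BZ\le CT^{1/2}\mu^*+C_\theta b(T)^2r$. The added term $\int|\partial\eta|E$ is a finite constant, since $E\in L^2_{\rm loc}$, and is absorbed in $CT^{1/2}\mu^*$. ∎

### 5.2. The isoperimetric deficit of balls

Fix a ball $\Omega_*$ about the origin of the $x$-coordinates that contains $F_\sigma^{-1}(B_{3L})$ for all $\sigma\le1$. If $\Omega\supset\Omega_*$, then
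$$|\Omega|_{g_\sigma}=\int_{F_\sigma(\Omega)}e^Hdy+O(1),\qquad|\partial\Omega|_{g_\sigma}=\int_{\partial F_\sigma(\Omega)}\mathsf a(\nu)\,dS.\tag{5.6}$$

For $B=B(q,\ell)$ with $\ell\ge1$, let $\Omega_\ell=\Omega_*\cup F_\sigma^{-1}(B)$. Its $g_\sigma$-area is at most
$$\omega\rho_\ell^{n-1}:=C+\int_{\partial B}\mathsf a(\nu)\,dS .$$
Define
$$\mathcal D(\ell)=\frac1{2(n-1)}\Big(n\int_BH-\ell\int_{\partial B}H\Big),\qquad\operatorname{err}(\ell)=\ell+\ell\int_{\partial B}E^2+\int_B(E^2+\ell Z).$$

**Lemma 5.2.** *We have $\big((\rho_\ell/\ell)^{n-1}-1\big)^2\le C\ell^{-n}\operatorname{err}(\ell)$ and*
$$|\Omega_\ell|_{g_\sigma}-\tfrac\omega n\rho_\ell^n\ge\mathcal D(\ell)-C\operatorname{err}(\ell).$$

*Proof.* The first claim follows from $|\mathsf a-1|\le CE$ and the Cauchy–Schwarz inequality. By the divergence theorem and (5.4),
$$\ell\int_{\partial B}(A-I)\nu\cdot\nu=\int_B\big(\operatorname{tr}(A-I)+(y-q)\cdot\operatorname{div}A\big)=\frac{n-2}2\int_BH+O(\operatorname{err}).$$
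Hence
$$\omega\rho_\ell^{n-1}=\omega\ell^{n-1}+\frac12\int_{\partial B}H+\frac{n-2}{2\ell}\int_BH+O(\operatorname{err}/\ell).$$
Also $|\Omega_\ell|_{g_\sigma}\ge\frac\omega n\ell^n+\int_BH-C\operatorname{err}$. The second claim now follows from the first and the inequality $(1+s)^{n/(n-1)}\le1+\frac n{n-1}s+Cs^2$, valid for $s\ge-1$. ∎

Note that, as distributions,
$$-\Delta\,\tfrac12(\ell^2-|y-q|^2)_+=n1_B-\ell\,dS|_{\partial B}.\tag{5.7}$$
The same weight appears in the smooth setting in [Yu, Proposition 2.1].

**Proposition 5.3.** *(I) implies (F).*

*Proof.* By Proposition 4.2, (D) holds. Fix $q$ and a large $r$, and let $\ell\in[r,2r]$. Choose $\sigma$ so that $g_\sigma$ and $g_0$ agree up to a factor $1+r^{-n}$ on a compact set containing all the $\Omega_\ell$.

By Lemma 5.2, $\rho_\ell^2\le C(r^2+\operatorname{err})$ and $\rho_\ell^n\le C(r^n+\operatorname{err})$. So (I) and Lemma 5.2 give
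$$\mathcal D(\ell)\le C\big(r^2+\operatorname{err}(\ell)\big).$$
Average this against a fixed smooth probability density in $\ell/r\in(1,2)$. Let $\Psi\ge0$ be the corresponding average of $\frac12(\ell^2-|y-q|^2)_+$. Then $|\Delta\Psi|\le C$, and $\Psi\ge r^2/4$ on $B(q,r/2)$. By (5.7) and Lemma 5.1,
$$-\int H\Delta\Psi\le r^2\big(C\theta^{1/2}\mu^*+C_\theta\big).$$

We split $H=\eta\int_\sigma^\infty R\,dt$ at $T=\theta r^2$. The earlier times contribute at most $C\theta r^2\mu^*$, by Lemma 5.1. For the later times, removing $\eta$ costs $O(1)$, and (5.2) gives
$$-\int_T^\infty\!\!\int R\,\Delta\Psi\ge\int R(T)\Psi-C_\theta r^2 .$$
Since $\int R_-(T)\le C$, we conclude that
$$\int_{B(q,r/2)}R_+(T)\le C\theta^{1/2}\mu^*+C_\theta\quad\text{for every }q.$$

Duhamel's formula for (5.2) on $[T,r^2]$ now gives $R(\cdot,r^2)\le r^{-n}(C\theta^{1/2}\mu^*+C_\theta)$. Therefore
$$\mu^*(r)\le C\theta^{1/2}\mu^*(r)+C_\theta .$$
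Fixing $\theta$ small shows that $\mu^*(r)$ is bounded as $r\to\infty$. Letting $r\to\infty$ in Lemma 3.2 gives (F). ∎

### 5.3. The mass of the flow

Now assume (F). Then $\mu^*$ is bounded, and $b(T)\to0$ by (3.3). Letting first $r\to\infty$ and then $\theta\to0$ in Lemma 5.1 gives
$$\sup_q\int_{B(q,r)}(E^2+rZ)=o(r^2).\tag{5.8}$$
As in (5.5), we also have
$$\|\operatorname{Ric}(t)\|_{L^2(|y|\ge L)}+\sqrt t\,\|\nabla\operatorname{Ric}(t)\|_{L^2(|y|\ge L)}\le\varpi\,t^{-1/2}.\tag{5.9}$$
By (3.4), the following limit exists (cf. [Li] for smooth asymptotically flat flows):
$$\mathcal M=2(n-1)\omega\,\mathfrak m:=\lim_{t\to\infty}\int R\,dv_t .$$
Let $k_t$ be the Euclidean heat kernel and let $G=\int_0^\infty k_t\,dt=\frac{|y|^{2-n}}{(n-2)\omega}$.

**Lemma 5.4.** *Assume (F). Then, for $D\ge1$,*
$$\limsup_{t\to\infty}\int_{|x|\ge D\sqrt t}|R|\,dv_t\le\frac CD.\tag{5.10}$$
*Moreover, uniformly in $\sigma$,*
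$$\sup_q\int_{B(q,r)}|H-\mathcal MG|=o(r^2),\qquad H\ge\mathcal MG-o(|y|^{2-n})\ \text{ as }|y|\to\infty,\qquad H\ge-C.\tag{5.11}$$

*Proof.* Apply (3.4) on $[t_0,t]$ to a cutoff $\zeta$ that vanishes on $B_{D\sqrt t/2}$ and equals $1$ outside $B_{D\sqrt t}$. This gives
$$\int R\zeta\,dv_t\le\int|R|\zeta\,dv_{t_0}+\frac CD+2\int_{t_0}^\infty\!\!\int|\operatorname{Ric}|^2 .$$
Letting $t\to\infty$ and then $t_0\to\infty$, and using Lemma 3.1(d), we obtain (5.10). By (5.1), it also holds in the $y$-coordinates.

Duhamel's formula for (5.2) gives $R(t)=k_{(1-\theta)t}*R(\theta t)+o(t^{-n/2})$ for each fixed $\theta$. Letting $\theta\to0$ and using (5.10), we find
$$\sup_y|R(y,t)-\mathcal Mk_t(y)|=o(t^{-n/2}).$$
Thus $\int_{\theta r^2}^\infty(R-\mathcal Mk_t)\,dt=o(r^{2-n})$ uniformly in $y$.

The times before $\theta r^2$ contribute at most $C\theta r^2$ to the integral in (5.11), by Lemma 5.1. On $\{|y|=r\}$ and for small $\theta$, they contribute at least $-C\theta r^{2-n}$ to $H-\mathcal MG$, by Lemma 3.1(d). Letting $\theta\to0$ proves the first two claims in (5.11). The third follows from Lemma 3.1(d). ∎

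## 6. Constructing the coordinate chart

The maps $F_\sigma$ need not remain uniformly bilipschitz as $\sigma\to0$. We therefore stop the flow at a small time depending on the point, and then repair the resulting map using Appendix A.

Let $\mathcal N(s)=\min\{s^2,s^{2^*}\}$. For a smooth map $F$, let $D_F(x)$ be the distance from $dF(x)$ to the set of orientation-preserving isometries $(\mathbb R^n,g_0(x))\to(\mathbb R^n,\delta)$.

*Proof of Theorem 2.4.* By Lemma 3.3 and Proposition 5.3, (F) holds. We first show that
$$\int\mathcal N(E)\,dy<\infty.\tag{6.1}$$
By (5.9), $\int_0^1\varpi|\operatorname{Ric}|\,dt$ lies in $L^2(|y|\ge L)$. For the later times, let $\Theta=\int_1^\infty|\operatorname{Ric}|^2dt$, which lies in $L^1(dy)$ by (F). For every $T>0$, (D) gives
$$\int_1^\infty|\operatorname{Ric}|\,dt\le(T\Theta)^{1/2}+CT^{-\gamma}.$$
The choice $T=\Theta^{-2/n}$ bounds this by $C\Theta^{1/2^*}$. Thus $E$ is bounded by a function in $L^2+L^{2^*}$, which proves (6.1).

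Choose a smooth radial function $\sigma:\mathbb R^n\to(0,1]$, so small and slowly varying that
$$|\partial\sqrt\sigma|(x)+|g_{\sigma(x)}-g_0|(x)\le e^{-|x|}.$$
Put $F(x)=F_{\sigma(x)}(x)$. Since $F_t$ is constant along worldlines,
$$dF=dF_\sigma\circ(I-X\otimes d\sigma),\qquad|X||d\sigma|\le c_n\varepsilon e^{-|x|}.$$
In particular $F$ is a local diffeomorphism. It is injective, because along a worldline the function $t-\sigma(x(t))$ has positive derivative at each of its zeros.

Write $\Lambda=\Lambda(F(x),\sigma(x))$. The singular values of $dF_\sigma$, measured from $g_\sigma$ to $\delta$, lie in $[e^{-\Lambda},e^\Lambda]$. Hence
$$D_F\le C(e^\Lambda-1)+Ce^{-|x|},\qquad\det dF\ge C^{-1}e^{-n\Lambda}.$$
For $|y|\ge L$ we have $\mathcal N(e^\Lambda-1)e^{n\Lambda}\le C\mathcal N(E)$. Changing variables in (6.1) therefore gives $\int\mathcal N(D_F)\,dx<\infty$. Also $|F-F_1|\le C$ by (5.1).

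Lemma A.1 now provides a diffeomorphism $\Psi$, and $\Phi'=\Psi\circ\Phi$ is the required chart. ∎

## 7. The masses at infinity

### 7.1. The isoperimetric mass

Call a sequence $(\Omega_j)$ *centered* if there are $r_j\to\infty$ such that $B_{(1-o(1))r_j}\subset F_1(\Omega_j)\subset B_{(1+o(1))r_j}$.

**Proposition 7.1.** *If (F) holds, then $m_{\rm iso}(g_0)=\max\{\mathfrak m,0\}$. Moreover, $\mathfrak m$ is the supremum of $\limsup m(\Omega_j)$ over centered sequences.*

*Proof. Lower bounds.* If $H$ is replaced by $\mathcal MG$, then $\mathcal D(\ell)$ becomes $\frac12\omega\mathfrak m(\ell^2-|q|^2)_+$, by (5.7). Choose $\sigma$ as in Proposition 5.3. By (5.8) and (5.11), there is $\ell\in[r,2r]$ with
$$\big|\mathcal D(\ell)-\tfrac12\omega\mathfrak m(\ell^2-|q|^2)_+\big|+\operatorname{err}(\ell)=o(r^2).$$
For $q=0$, Lemma 5.2 gives a centered sequence with $m(\Omega_\ell)\ge\mathfrak m-o(1)$. For $|q|=3r$, it gives $m(\Omega_\ell)\ge-o(1)$. By Lemma 3.3, $m_{\rm iso}\ge\max\{\mathfrak m,0\}$.

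*Upper bounds.* Consider a sequence of sets $\Omega$ with $\rho(\Omega)\to\infty$ and $m(\Omega)\ge-C$. Define $r$ by $|\Omega|=\omega r^n/n$, so that $\rho(\Omega)\le(1+o(1))r$. We pass to subsequences freely.

*Step 1: localization.* The Euclidean isoperimetric ratio of $\Omega$ is within $c_n\varepsilon$ of the optimal one. By [FMP], some ball $B(x_*,2r)$ contains all but $c_n\sqrt\varepsilon\,r^n$ of its volume. Let $V(\ell)=|\Omega\setminus B(x_*,\ell)|$.

Given $a=a(n)$, if $\varepsilon$ is small, then there is $\ell\in[2r,3r]$ with
$$|\partial(\Omega\cap B(x_*,\ell))|\le|\partial\Omega|-aV(\ell)/r .$$
Otherwise, the isoperimetric inequality for $\Omega\setminus B(x_*,\ell)$ gives $V^{(n-1)/n}\le c_n|V'|$ almost everywhere. This forces $V(3r)=0$, and then $\ell=3r$ works. For large $a(n)$, replacing $\Omega$ by $\Omega\cap B(x_*,\ell)$ does not decrease $m(\Omega)$.

Next, among the sets $\Omega\cup2^k\Omega_*$ with $k\ge0$, take one of least perimeter. This lowers $m(\Omega)$ by at most $o(1)$. We rename the new set $\Omega$ and its volume radius $r$. Then
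$$\Omega_*\subset\Omega\subset B(x_*,Cr)\cup B_{Cr},\qquad|\partial\Omega\cap B_s|\le Cs^{n-1}\ \text{ for all }s,\tag{7.1}$$
where the last bound follows from minimality. If $|x_*|/r\to\infty$, then the adjoined ball is $\Omega_*$ itself. A centered sequence already satisfies (7.1) with $x_*=0$, and we leave it unchanged.

Choose $\sigma$ so that the volume and area of $\Omega$ for $g_\sigma$ differ from those for $g_0$ by at most $1$. Let $\tilde\Omega=F_\sigma(\Omega)$, and let $\pi=\mathsf a(\nu)\,dS$ be the area measure on $\partial\tilde\Omega$. By (5.1) and (7.1), $\pi(B_s)\le Cs^{n-1}$.

*Step 2: a sharp lower bound for the area.* We will apply Lemma B.1 to $A$, after cutting off the region where $A$ is far from $I$. Fix $t_0$ such that $\Lambda(\cdot,t_0)$ is everywhere small, and put
$$\Theta_0=\int_\sigma^{t_0}t^{3/4}|\operatorname{Ric}|^2dt .$$
By (5.9), $\Theta_0$ is bounded in $W^{1,1}(|y|>L)$ independently of $\sigma$. Also $\int_\sigma^{t_0}|\operatorname{Ric}|\,dt\le C\Theta_0^{1/2}$.

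Composing $\Theta_0$ with a cutoff function, and cutting off near the origin, we obtain a smooth $\vartheta:\mathbb R^n\to[0,1]$ with
$$\int\big(1-\vartheta+|\partial\vartheta|\big)\le C,\qquad|A-I|+|H|\le\tfrac12\ \text{ on }\operatorname{supp}\vartheta .$$
The symmetric part $(\vartheta A)^s$ is nonnegative, and (5.4) gives
$$\big(\det(\vartheta A)^s\big)^{\frac1{n-1}}\ge e^H-\frac n{2(n-1)}H-CE^2-C(1-\vartheta).$$
By (5.8), $\int_{\tilde\Omega}|\operatorname{div}(\vartheta A)|=o(r)$. So Lemma B.1, together with (5.6), (5.8) and (5.11), gives
$$\int_{\partial\tilde\Omega}|A^T\nu|\,dS\ge\omega r^{n-1}-\frac{n\mathcal M}{2r}\int_{\tilde\Omega}G-o(r).$$

The rest of the area is $\int(1-e^{-H/2})\,d\pi$. By (5.11) and the bound on $\pi(B_s)$, this is at least $\frac{\mathcal M}2\int G\,d\pi-o(r)$. Therefore
$$|\partial\Omega|\ge\omega r^{n-1}-\frac{\mathcal M}{2r}\Big(n\int_{\tilde\Omega}G-r\int G\,d\pi\Big)-o(r).\tag{7.2}$$

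*Step 3: passing to the limit.* If $|x_*|/r\to\infty$, then the bracket in (7.2) is $o(r^2)$, so $m(\Omega)\le o(1)$.

Otherwise, rescale by $1/r$. The rescaled functions $\vartheta1_{\tilde\Omega}$ are bounded in $BV$ and have uniformly bounded support. They converge in $L^1$ to the indicator of a set $\Omega_\infty$ of volume $\omega/n$. The rescaled measures $r^{1-n}\pi$ converge to a measure $\pi_\infty$ of total mass at most $\omega$.

For a test field $\xi$, apply the divergence theorem to $\vartheta A\,\xi(y/r)$ on $\tilde\Omega$. By (5.8) and (5.11), in the limit we obtain
$$\int_{\Omega_\infty}\operatorname{div}\xi\le\int|\xi|\,d\pi_\infty .$$
So the perimeter measure of $\Omega_\infty$ is at most $\pi_\infty$. By the equality case of the isoperimetric inequality, $\Omega_\infty$ is a ball $B(p,1)$ and $\pi_\infty$ is its surface measure.

The bound on $\pi(B_s)$ lets us pass to the limit near the pole of $G$. By (5.7), the bracket in (7.2) equals $\frac12(1-|p|^2)_+r^2+o(r^2)$. Hence
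$$m(\Omega)\le\mathfrak m\,(1-|p|^2)_++o(1).$$
For a centered sequence $p=0$. This proves both upper bounds. ∎

### 7.2. The $C^0$ ADM mass

*Proof of Theorem 2.5.* We return to the $x$-coordinates, where now $h_0=g_0-\delta\in L^{2^*}$. By (3.1) (cf. [SSS]),
$$\frac d{dt}\int|h|^2\psi_{p,r}+\int|\partial h|^2\psi_{p,r}\le Cr^{-2}\int|h|^2\psi_{p,r}.$$
Splitting off a compactly supported part of $h_0$ and using Hölder's inequality shows that $\sup_p\int|h_0|^2\psi_{p,r}=o(r^2)$. Hence, uniformly in $p$,
$$\sup_{t\le r^2}\int|h|^2\psi_{p,r}+\int_0^{r^2}\!\!\int|\partial h|^2\psi_{p,r}=o(r^2).\tag{7.3}$$
Interior estimates give $\sup|\partial^kh(t)|=o(t^{-k/2-\gamma})$ as $t\to\infty$. In particular, (D) holds.

The next identity is an integral version of the distortion estimate in [BG2]. Suppose that $\zeta$ is constant on $B_{r/2}$ and $|\partial^k\zeta|\le Cr^{-k}\psi_{0,r}$ for $k\le4$. The scalar curvature differs from its linearization by terms $\partial h*\partial h+\partial(h*\partial h)$. Together with (3.1), this gives
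$$\frac d{dt}\langle h,\zeta\rangle=\int R\,\Delta\zeta\,dx+O\Big(\int\big(r^{-2}|\partial h|^2+r^{-3}|h||\partial h|\big)\psi_{0,r}\Big).$$
Fix $\theta\in(0,1)$ and integrate up to $T=\theta r^2$. By (7.3) and the pointwise decay at time $T$,
$$\langle h_0,\zeta\rangle=\int R(T)\zeta\,dx-\int_0^T\!\!\int R\,\Delta\zeta\,dx\,dt+o(1)\quad\text{as }r\to\infty.\tag{7.4}$$
By Lemma 3.2, the double integral is at most $C\theta\mu(0,r,T)$ in absolute value.

Suppose that (F) holds. Take $\zeta=\zeta_r$ in (7.4), and let first $r\to\infty$ and then $\theta\to0$. By (5.10), $\langle h_0,\zeta_r\rangle\to\mathcal M$. So $m(g,\Phi)=\mathfrak m$, and the upper limit is a limit.

Conversely, suppose that $m(g,\Phi)<\infty$. Take $\zeta=\sum_{k\ge0}4^{-nk}\zeta_{2^kr}$. This function is comparable to $\psi_{0,r}$, and $\langle h_0,\zeta\rangle\le C$. By (7.4) and Lemma 3.1(d),
$$\mu(0,r,T)\le C+C\theta\mu(0,r,T)+o(1).$$
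Fixing $\theta$ small and letting $r\to\infty$ in Lemma 3.2 gives (F).

By Lemma 3.3 and Propositions 5.3 and 7.1, (F) is also equivalent to $m_{\rm iso}(g)<\infty$. So either both masses are $+\infty$, or $m(g,\Phi)=\mathfrak m$ and $m_{\rm iso}(g)=\max\{\mathfrak m,0\}$.

It remains to show that $\mathfrak m$ is independent of the chart. Let $\phi$ be either $F_1$ or the transition map between two charts as in the theorem. Then $\phi$ is bilipschitz near infinity, and the mean of $|\phi^*\delta-\delta|^2$ over large annuli tends to zero. For $F_1$ this follows from (5.8) and (7.3). By (2.1), every blow-down of $\phi$ is a linear isometry, so $|\phi(x)|/|x|\to1$.

The two charts therefore determine the same centered sequences. By Proposition 7.1, they determine the same $\mathfrak m$. ∎

## Appendix A. Mollification at a stopping scale

The following lemma combines mollification at a varying scale, as in [BG2, Appendix B], with the idea of Lipschitz truncation [AF].

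**Lemma A.1.** *Let $F:\mathbb R^n\to\mathbb R^n$ be smooth and within bounded distance of a bilipschitz homeomorphism $F_1$, and suppose that $\int\mathcal N(D_F)<\infty$. Then there is a diffeomorphism $\Psi$ from the complement of a compact set onto the complement of a closed ball such that*
$$\Psi^*\delta-g_0\in L^{2^*},\qquad\limsup_{|x|\to\infty}|\Psi^*\delta-g_0|\le c_n\limsup_{|x|\to\infty}|g_0-\delta| .$$

*Proof.* Let
$$\lambda(x)=\sup_z\Big(|g_0-\delta|(z)+\frac1{\log(10+|z|)}\Big)\min\Big\{1,\frac{1+|z|}{1+|x|}\Big\}.$$
This function is at most $1$, varies by a factor of at most $2$ on each dyadic annulus, and tends to $\limsup|g_0-\delta|$ at infinity.

Call a ball $B(z,s)$ with $s\le(1+|z|)/10$ *bad* if the mean of $D_F^2$ over it exceeds $2\lambda(z)^2$. Since $\mathcal N(a)\ge\lambda^{2^*-2}a^2$ for $a\ge\lambda$, a bad ball satisfies
$$\lambda(z)^{2^*}|B(z,s)|\le\int_{B(z,s)}\mathcal N(D_F).\tag{A.1}$$
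In particular $s=o(|z|)$.

Let $\varrho_0(x)$ be the supremum of $(2s-|x-z|)_+$ over all bad balls, or $0$ if there are none. Then $\varrho_0$ is $1$-Lipschitz and $\varrho_0=o(|x|)$. Let $U=\{\varrho_0>0\}$. Vitali's covering lemma on each dyadic annulus, together with (A.1), gives
$$\int_U\lambda^{2^*}<\infty .$$
No bad ball is centered outside $U$, so $D_F^2\le2\lambda^2\le2$ there. Hence $D_F\in L^{2^*}(\mathbb R^n\setminus U)$.

Choose a smooth function $\varrho>\varrho_0$ with $|\partial\varrho|\le2$. The difference $\varrho-\varrho_0$ can be made smaller than any prescribed positive continuous function. With an even mollifier $\kappa$ supported in $B_1$, put
$$\Psi(x)=\int F(x-\varrho(x)z)\kappa(z)\,dz .$$
For every constant matrix $Q$,
$$d\Psi(x)-Q=\int\big(dF(x-\varrho z)-Q\big)(I-z\otimes d\varrho)\,\kappa(z)\,dz.\tag{A.2}$$

For large $|x|$, the ball $B(x,\varrho(x))$ satisfies the radius restriction and is not bad. So (2.1) and (A.2) give $\operatorname{dist}(d\Psi,SO(n))\le c_n\lambda$, and hence $|\Psi^*\delta-g_0|\le c_n\lambda$. Outside $U$, we take $Q=dF(x)$ in (A.2). If $\varrho-\varrho_0$ is small enough, this gives $D_\Psi\le D_F+e^{-|x|}$. Both estimates of the lemma follow.

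Finally, $\Psi$ is a local diffeomorphism on some $\{|x|\ge r_0\}$, and it is proper because $|\Psi-F_1|=o(|x|)$. Let $W$ be the exterior of a closed ball containing $\Psi(\partial B_{r_0})$. Then $\Psi^{-1}(W)\cap\{|x|>r_0\}$ is a covering space of the simply connected set $W$. Each of its components maps diffeomorphically onto $W$, and so is unbounded. Since the covering space contains a connected neighborhood of infinity, it has only one component. ∎

## Appendix B. A determinant inequality

The next inequality is due to Serre [Ser] for symmetric matrices. His proof uses only the symmetric part, and we include it for completeness.

**Lemma B.1.** *Let $A$ be a smooth matrix field on $\mathbb R^n$ with symmetric part $A^s\ge0$, and let $\Omega$ be a bounded set of finite perimeter. Then*
$$\int_{\partial\Omega}|A^T\nu|+\int_\Omega|\operatorname{div}A|\ge\omega\Big(\frac n\omega\int_\Omega(\det A^s)^{\frac1{n-1}}\Big)^{\frac{n-1}n}.$$

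*Proof.* Multiplying $A$ by mollifications of $1_\Omega$, we reduce to the case in which $A$ has compact support and the integrals are over $\mathbb R^n$, with no boundary term. Let $f=(\det A^s)^{1/(n-1)}$ and $V=\int f$. We may assume that $V>0$.

By the theorems of Brenier and McCann (see [McC]), there is a convex function $\phi$ with $|\nabla\phi|\le1$ whose Alexandrov Hessian satisfies $\det D^2\phi=\omega f/(nV)$ almost everywhere on $\{f>0\}$. The singular part of the distributional Hessian is nonnegative. So the arithmetic-geometric mean inequality gives
$$\int|\operatorname{div}A|\ge\int\operatorname{tr}(A^sD^2\phi)\ge n\int(\det A^s\det D^2\phi)^{1/n}=n\Big(\frac\omega{nV}\Big)^{1/n}V. \qquad∎$$
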